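\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[totalwidth=17cm,totalheight=24cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Roman{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\def\ZZ{\mathbb{Z}}
\def\RR{\mathbb{R}}
\def\CC{\mathbb{C}}
\def\CP{\mathbb{CP}}
\def\th{\vartheta}
\def\bth{\boldsymbol{\vartheta}}
\def\bx{\boldsymbol{x}}
\def\MS{\mathcal{MS}ph}
\def\TS{\mathcal{TS}ph}
\def\Mcal{\mathcal{M}}
\def\Ccal{\mathcal{C}}
\def\MCG{\mathrm{MCG}}

\begin{document}

\title{Connectedness of moduli spaces of spherical surfaces\\ of positive genus with non-resonant angles}
\author{Claude}
\date{Autonomous unpublished manuscript}
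\maketitle

\begin{abstract}\noindent
We prove that the moduli space of spherical surfaces of genus $g\geq 1$ with conical points of angles $2\pi\th_1,\dots,2\pi\th_n$ is connected whenever no non-empty signed sum of distinct entries of $(\th_1,\dots,\th_n)$ is an integer. There is no restriction on the genus, on the number of points or on the size of the angles. The space of marked spherical surfaces is connected too. In genus zero the analogous statement is known to be false.
\end{abstract}

\section{Introduction}

Consider metrics of constant curvature on a compact surface of genus $g$, with $n$ conical points of assigned angles $2\pi\bth=2\pi(\th_1,\dots,\th_n)$. In curvature $0$ or $-1$ each conformal class contains essentially one such metric, and so their moduli space is a copy of $\Mcal_{g,n}$. In curvature $1$ both existence and uniqueness can fail, and little is known about the global shape of the moduli space $\MS_{g,n}(\bth)$.

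Its local shape is well understood. If no $\th_i$ is an integer, then the monodromy identifies it locally with a relative $\mathrm{SU}_2$-representation space \cite{Luo}. Mondello and Panov \cite[Theorem IV]{MP3} proved that, apart from a few special cases, the smooth locus of this representation space is connected.

However, the monodromy map is only a local homeomorphism, and connectedness need not pass to the moduli space. In fact, by \cite[Theorem B]{MP2} there are open sets of angles for which $\MS_{0,m+3}(\bth)$ has at least $3^m$ components. The introduction of \cite{MP2} leaves open whether such phenomena occur in higher genus.

In this paper we show that they do not, for all angles outside an explicit locally finite arrangement of hyperplanes.

\subsection{Setting}

{\bf Surfaces.} We denote by $S$ a compact, connected, oriented surface of genus $g$ with marked points $\bx=(x_1,\dots,x_n)$, where $n\geq1$ and $2g-2+n>0$. We write $\dot S=S\setminus\bx$.

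{\bf Angles.} From now on a conical point {\it of angle $\alpha$} has total angle $2\pi\alpha$. A {\it spherical metric} with angles $\bth\in\RR^n_{>0}$ has curvature $1$ on $\dot S$ and angle $\th_i$ at $x_i$. Its area is $2\pi\chi(\bth)$, where
\[
\chi(\bth):=2-2g+\sum_i(\th_i-1).
\]

{\bf Resonances.} The vector $\bth$ is {\it non-resonant} if
\[
\varepsilon_1\th_1+\dots+\varepsilon_n\th_n\notin\ZZ\qquad\text{for all }0\neq\varepsilon\in\{0,\pm1\}^n .
\]
The connected components of the non-resonant set are open and convex, and we call them {\it chambers}. The sign of $\chi$ is constant on each chamber.

{\bf Moduli spaces.} Let $\TS_{g,n}(\bth)$ be the space of spherical metrics with angles $\bth$ up to isotopy. Convergence means convergence of the conformal structures together with smooth convergence on compact subsets of $\dot S$. The quotient by the pure mapping class group $\MCG_{g,n}$ is $\MS_{g,n}(\bth)$. For $U\subset\RR^n_{>0}$ we write $\TS_{g,n}(U)$ and $\MS_{g,n}(U)$ for the spaces of metrics with angles in $U$.

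{\bf Footballs and triangles.} A {\it football} is a rotationally symmetric spherical sphere with two conical points of the same angle, and its {\it parallels} are the orbits of the rotations. A {\it triangle} is a spherical sphere with three conical points.

\subsection{Main results}

\begin{maintheorem}[Connectedness of the moduli space]\label{main:moduli}
Let $g\geq1$ and $n\geq 1$, and let $\bth\in\RR^n_{>0}$ be non-resonant with $\chi(\bth)>0$. Then $\MS_{g,n}(\bth)$ is connected.
\end{maintheorem}

The inequality $\chi(\bth)>0$ is just the condition for non-emptiness \cite[Theorem A]{MP2}. The closest earlier result is due to Eremenko, Mondello and Panov \cite{EMP}. They determined the topology of $\MS_{1,1}(\th)$, and in particular proved that it is connected if $\th$ is not an odd integer. This is the base of our induction. We know of no published connectedness result for any other $(g,n)$ with $g\geq1$ and arbitrarily large angles.

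The conclusion survives the introduction of a marking.

\begin{maintheorem}[Connectedness of the Teichm\"uller space]\label{main:teich}
Under the same hypotheses, $\TS_{g,n}(\bth)$ is connected. In particular, the forgetful map induces a surjection from the orbifold fundamental group of $\MS_{g,n}(\bth)$ onto $\MCG_{g,n}$.
\end{maintheorem}

Neither hypothesis can simply be dropped. Genus zero was discussed above, and $\MS_{1,1}(2m+1)$ has $\lceil m(m+1)/6\rceil$ components \cite{EMP}. Our method does not treat resonant angles.

\begin{question}[Resonant angles]
Is $\MS_{g,n}(\bth)$ connected for all $g\geq2$ and all $\bth$ with $\chi(\bth)>0$?
\end{question}

The proof goes through the boundary of the moduli space. In Section~\ref{sec:deg} we show that a degenerating spherical surface breaks into spherical and flat pieces joined by necks, and that the angles of the necks can be made non-integral. In Section~\ref{sec:red} we deduce that every component contains surfaces in which a pair of pants has become tiny and almost flat. In Section~\ref{sec:conn} we join all such surfaces to a standard family, in which almost all the area is carried by one football along a non-separating curve.

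The scheme of degenerating and arguing by induction comes from the classification of components of strata of differentials \cite{KZ,Boissy,Lee}. The decomposition into pieces is modelled on \cite{BCGGM} and on the bubbling analysis of \cite{MP2}. The singular pieces met in Lemma~\ref{lem:closed} are the hemispherical surfaces of \cite[Theorem $\widehat{\rm VII}$]{MP3} and their flat analogues.

\section{Known results and flat surfaces}

Here we list the results that we quote, and we prove two lemmas on flat surfaces.

\subsection{Known results}

For $\kappa\geq0$ let $G_\kappa\subset\mathrm{PSL}_2(\CC)$ be the group of orientation-preserving isometries of $4|dw|^2/(1+\kappa|w|^2)^2$. These Lie groups form a smooth family. If $\kappa=s^2>0$, then a $\CP^1$-structure with holonomy in $G_\kappa$ gives a spherical metric after multiplying lengths by $s$.

\begin{itemize}
\item[(K1)] Given a $\CP^1$-structure on a compact surface with boundary, every nearby representation is the holonomy of a nearby structure. This structure depends smoothly on the representation, and it is unique up to isotopy and to changes of a collar of the boundary (Ehresmann--Thurston, see \cite{CEG}).
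\item[(K2)] If $\chi(\dot S)<0$, then the holonomy of a spherical metric cannot consist of rotations about one axis with all conical points developing onto this axis. So it is non-coaxial if no angle is an integer \cite[Theorem $\widehat{\rm VII}$]{MP3}. Metrics with non-integral angles form a manifold, locally identified with the representation space \cite{Luo}, on which the angle map is a submersion \cite[Section 3.5]{MP3}. A connected spherical surface with non-integral angles and $\chi(\dot S)\geq0$, $n\geq 1$, is a football \cite{Tr2}.
\item[(K3)] A triangle is determined by its angles if none of them is an integer. The non-integral triples that occur form one open tetrahedron in each unit cube of $\RR^3_{>0}$. Its four facets lie on planes $\pm\th_1\pm\th_2\pm\th_3=\text{odd}$, one for each choice of signs up to an overall sign \cite{Er,MP1}.
\item[(K4)] $\MS_{1,1}(\th)$ is connected if $\th>1$ is not an odd integer \cite[Theorem A]{EMP}.
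\item[(K5)] Given real numbers $e_j$ with $\sum(e_j-1)=2g-2$, every pointed Riemann surface of genus $g$ carries a flat conformal metric with length density comparable to $|z|^{e_j-1}$ at the $j$-th point. It is unique up to scale and depends continuously on the data. This amounts to solving a Poisson equation, see \cite{Tr1}.
\end{itemize}

\subsection{Flat surfaces}

\begin{definition}[Flat surface]
A {\it flat surface} is a compact Riemann surface with $N$ {\it special points} and a flat conformal metric $|dw|^2$, taken up to scale, whose length density is comparable to $|z|^{e_j-1}$ at the $j$-th special point. Away from the special points the developing map $w$ is locally injective, and it may have simple poles, called {\it bubbles}. A special point is a {\it vertex} if its {\it exponent} $e_j$ is positive, and an {\it end} otherwise. A flat sphere with three special points is a {\it pants}, denoted by $(e_1,e_2,e_3)$.
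\end{definition}

We always assume $2g'-2+N>0$, where $g'$ is the genus. If there are $k$ bubbles, then
\begin{equation}\label{eq:GB}
\textstyle\sum_j e_j=2g'-2+N+2k .
\end{equation}
In particular, there is always a vertex. An end of non-integral exponent $-\alpha$ is isometric to the end of a Euclidean cone of angle $\alpha$.

\begin{lemma}[Flat spheres]\label{lem:spheres}
Let $k\geq0$ be an integer.
\begin{itemize}
\item[(i)] For non-integral $e_1,e_2,e_3$ with sum $1+2k$ there is a unique pants $(e_1,e_2,e_3)$, and it depends continuously on the exponents. If $e_1$ tends to an integer $-j\leq0$ and $e_2,e_3$ tend to non-integers, then it converges to a pants whose holonomy at the first point is a non-zero translation.
\item[(ii)] Let $e_1+\dots+e_4=2+2k$, with no $e_i$ and no $e_i+e_j$ ($i\neq j$) integral. Then the moduli space of flat spheres with these exponents is connected.
\end{itemize}
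\end{lemma}

\begin{proof}
Put the last special point at $\infty$. Then $dw=\prod(z-z_i)^{e_i-1}Q^{-2}dz$ with $\deg Q=k$. Let $A=\prod(z-z_i)$ and $B=A\sum(1-e_i)/(z-z_i)$. The residues at the bubbles vanish if and only if $Q$ divides $AQ''+BQ'$. Any non-zero $Q$ with this property has simple roots away from the $z_i$, and it can vanish at $z_i$ only if $e_i$ is a positive integer.

We also note that the holonomy cannot fix a point of $\CC$ in the cases considered. Otherwise, taking this point as origin, $dw/w$ would be a $1$-form on the sphere with at least three poles and no zeros.

(i) The operator $A\partial^2+B\partial$ is triangular on polynomials, with diagonal entries $l(l+1-e_1-e_2)$. They are distinct because $e_3\notin\ZZ$. So there is a unique monic eigenvector $Q$ of degree $k$, and it is continuous in the exponents, also at $e_1=-j$. In that case the holonomy at the first point is a translation. If it were trivial, then the holonomy group would be generated by one rotation and would fix a point.

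(ii) Take $(z_1,z_2,z_3)=(0,\lambda,1)$ and $\nu_l=l(l+2-e_1-e_2-e_3)$. The operator $L_\lambda=A\partial^2+B\partial-\nu_kz$ is affine in $\lambda$ and preserves the polynomials of degree at most $k$. Since $e_4\notin\ZZ$, we have $\nu_l\neq\nu_k$ for $l<k$. So all eigenvectors have degree exactly $k$, and all eigenspaces are lines. Hence the moduli space is the part over $\lambda\neq0,1,\infty$ of the projective plane curve $\det(L_\lambda-q)=0$, which has degree $k+1$.

The matrix $L_0$ is triangular with distinct diagonal entries $-l(l+1-e_1-e_2)$. The same computation applies to $L_1$ and to the coefficient of $\lambda$, with $e_2+e_3$ and $e_1+e_3$ in place of $e_1+e_2$. So the curve is smooth over $\lambda=0,1,\infty$.

Elsewhere, by (K1), a flat sphere is locally determined by the translation part of its holonomy. This is a non-zero class in a $2$-dimensional twisted cohomology group, taken up to scale. So the curve is locally homeomorphic to $\CP^1$, and it has a single branch at every point. Two distinct components would meet by B\'ezout's theorem. Thus the curve is irreducible, and the moduli space is connected.
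\end{proof}

Period coordinates were used in a similar way for the spectral curves of Lam\'e equations in \cite{EGMP}. The next lemma adapts an argument of Chen \cite{Chen} for strata of meromorphic differentials.

\begin{lemma}[Flat surfaces degenerate]\label{lem:flat-deg}
Let $K$ be a connected flat surface with non-integral exponents and at least one end, which is not a pants. Then $K$ can be deformed, with fixed exponents, so that its conformal type leaves every compact subset of $\Mcal_{g',N}$.
\end{lemma}

\begin{proof}
First, bubbles cannot collide while the conformal type converges. Indeed, suppose that $l\geq1$ bubbles tend to a point of exponent $e$, where $e=1$ at an ordinary point. The limit metric has exponent $e-2l$ there. On the other hand, the Schwarzian derivatives of $w$ converge by the maximum principle, and so $|e-2l|=|e|$. This forces $e=l=1$.

So, if the statement fails, then the component $W$ of $K$ in its moduli space is compact.

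Let $c_i z^{e_i-1}dz$ be the leading term of $dw$ at a vertex ($i=1$) and at an end ($i=2$). Let $\|\cdot\|_i$ be the norm on the cotangent line at that point which is defined by the hyperbolic cusp. The function
\[
F=\log\big(|c_1|\,\|dz\|_1^{e_1}\big)-\log\big(|c_2|\,\|dz\|_2^{e_2}\big)
\]
is well defined on $W$, and it has a minimum.

Through the minimum, consider the locus on which the rotational part of the holonomy is constant. Inside the Teichm\"uller space of surfaces with $N+k$ points, it is cut out by $g'$ holomorphic equations for the periods of $d\log(dw)$ (cf.\ \cite{Veech}) and by $k$ residue equations. So it is an analytic set of dimension at least $2g'-3+N\geq1$, and $c_1/c_2$ is holomorphic on it.

By \cite[Corollary 7]{Wolpert}, the Chern form of $\|\cdot\|_i$ is $4/3$ times the Takhtajan--Zograf K\"ahler form of the $i$-th point. As $e_1>0>e_2$, the function $F$ is plurisuperharmonic on our locus, and so it is constant near the minimum. By strict positivity of those forms, the $N$-pointed Riemann surface is constant there too.

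But on a fixed Riemann surface the configurations of bubbles with given rotational holonomy form a compact analytic subset of a symmetric power of the punctured surface. This power is affine, so the subset is finite. This is a contradiction.
\end{proof}

\section{Degenerating sequences}\label{sec:deg}

In this section $(S_m)$ is a sequence of spherical surfaces of type $(g,n)$, whose angles converge to a vector $\bth\in\RR^n_{>0}$ with no integral entry. We pass to subsequences freely.

\subsection{Pieces and necks}

We can assume that the underlying pointed Riemann surfaces converge to a stable curve. The {\it special points} of a component are its marked points and its nodes. A {\it neck} is the annulus of $S_m$ that corresponds to a node. The conical points of a spherical surface will also be called vertices, and their angles exponents.

\begin{proposition}[Limits]\label{prop:limits}
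The following hold.
\begin{itemize}
\item[(i)] Each component has a scale $s_m$ such that the metrics, with lengths divided by $s_m$, converge to a {\rm piece}. Either $s_m=1$ and the piece is spherical, or $s_m\to0$ and the piece is flat. The developing maps converge as maps to $\CP^1$, also at the bubbles.
\item[(ii)] The exponent at $x_i$ is $\pm\th_i$. If it is $-\th_i$, then $x_i$ is the centre of a cap of a football, and we call it a {\rm tip}. The two exponents at a node are either $(\alpha,-\alpha)$ with $\alpha>0$ (a {\rm conical neck}) or $(-\alpha,-\alpha)$ with $\alpha\geq0$ (a {\rm band}). We call $\alpha$ the angle of the neck.
\item[(iii)] After rescaling, the sub-annuli of bounded modulus deep inside a conical neck are uniformly close to annuli in the cone of angle $\alpha$. A neck with $\alpha\notin\ZZ$ or $\alpha=0$ is a union of parallels of a football. A band with $\alpha\in\ZZ_{>0}$ is uniformly close, in the same sense, to the $\alpha$-fold cyclic cover of the sphere minus two discs, whose radii are small compared with their distance.
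\end{itemize}
\end{proposition}

\begin{proof}
Write the metric as $e^{2u_m}$ times the complete hyperbolic metric of $\dot S$. Then $-\Delta u_m=e^{2u_m}+1$, the right-hand side has bounded integral, and $u_m\to-\infty$ at the punctures. So the flux of $\nabla u_m$ through every level set is bounded, and
\[
\int_{c<u_m<c+t}|\nabla u_m|^2\leq Ct\qquad\text{for all $c$ and all $t>0$.}
\]
Fix a connected compact domain in a component, away from the special points, and let $c_m$ be a median of $u_m$ on it. It is bounded above, because the area is bounded. The Sobolev inequality, applied to the truncations of $u_m-c_m$, bounds this function in $L^1$. By the Brezis--Merle estimate \cite{BM}, it is then bounded in $C^\infty_{\rm loc}$ away from finitely many points at which area concentrates.

Hence the Schwarzian derivatives $q_m$ of the developing maps are locally bounded away from those points. By the maximum principle they are bounded near those points too. Likewise, $z^2q_m$ is bounded near the marked points and on each neck, where $z$ is a plumbing coordinate. So the $\CP^1$-structures converge on each component, with regular singularities at the special points. Moreover, deep inside a neck $z^2q_m$ tends to a constant $(1-\alpha^2)/2$, which is the same on both sides.

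Set $s_m=e^{c_m}$ if this tends to $0$, and $s_m=1$ otherwise. The limit metric is flat or spherical, and it induces the limit $\CP^1$-structure. Its holonomy is isometric, so $\alpha$ is real, and the local theory of regular singular points shows that its exponents are $\pm\alpha$. By Gauss--Bonnet, a neck with exponents $(e,e')$ has area $-2\pi(e+e')+o(1)$. So $e+e'\leq0$. This proves (i) and the statement on exponents in (ii).

Every rescaled limit taken deep inside a neck is a metric on $\CC^*$ whose developing map is a M\"obius transform of $z^\alpha$, or of $\log z$ if $\alpha=0$. Let $\alpha>0$. Such a limit is either a flat cone, or it absorbs area $4\pi\alpha$. The second case never occurs in a conical neck, and it occurs at exactly one place in a band. If $\alpha\notin\ZZ$ or $\alpha=0$, then the holonomy of the neck is close to that of the model and is non-trivial, so its invariant circles close up in the neck. The same arguments apply to punctured neighbourhoods of the marked points.
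\end{proof}

Across a conical neck, the {\it lower} piece (the one with the end) has a much smaller scale than the upper one. A {\it bottom piece} is a flat piece whose vertices are all marked points. Starting from any flat piece and descending through vertices, we reach a bottom piece. So there is one as soon as there is a node.

\subsection{Deformations of a piece}\label{sec:eq}

{\bf Wedges.} Choose one vertex in each flat piece $Q$. Descending through the chosen vertices, we reach a marked point $x(Q)$. For a vertex $v$ of any piece, let $x(v)=v$ if $v$ is a marked point, and let $x(v)=x(Q)$ if $Q$ is the piece below $v$.

There is a path from $x(v)$ to a small circle around $v$, and a path from $x(Q)$ to a large circle in any given end of $Q$. These paths climb through flat pieces and conical necks, and they avoid the bubbles. Several of them can be taken disjoint except at their origins.

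By Proposition~\ref{prop:limits}(iii), a point at distance $r$ from the origin along such a path is the centre of an embedded disc of radius $cr$, with $c$ independent of $m$. The rotation by $2\pi\delta$ about the developed origin moves this point by at most $2\pi|\delta|r$. So for $|\delta|\leq\delta_0$ we can cut the surface open along the final circle, and then cut and reglue it along the path by this rotation. This is done by interpolating between the identity and the rotation across the discs.

We call this operation a {\it wedge}. It is $(1+C|\delta|)$-bi-Lipschitz, it adds $\delta$ to the angle at the origin and, in the limit, to the angles of the necks crossed, and it multiplies the holonomy of the final circle by the rotation.

{\bf The equation of a piece.} Let $P$ be a piece of scale $s_m$, and set $\kappa_m=s_m^2$. Cut $S_m$ along circles around the special points of $P$. Let $b_{j,m}(\delta_j)\in G_{\kappa_m}$ be the holonomy of the $j$-th circle, as seen from the rest of the surface, after inserting a wedge $\delta_j$. At the ends of $P$ we set $\delta_j=0$. Consider the equation
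\[
R_m(M,N,F,\delta):=\prod_i[M_i,N_i]\prod_jF_j\,b_{j,m}(\delta_j)\,F_j^{-1}=1,\qquad M_i,N_i,F_j\in G_{\kappa_m}.
\]
The surface $S_m$ gives a solution. By (K1), every nearby solution gives a deformation of the part of $S_m$ that converges to $P$, to which the rest of the surface can be glued back. The angle at $x(v)$ changes by $\delta_v$.

The maps $R_m$ converge smoothly to a map $R$, in which $b_v(\delta_v)$ is the rotation by $2\pi(e_v+\delta_v)$ about the developed vertex $v$. We say that $P$ is {\it singular} if $dR$ is not surjective at $P$. By the implicit function theorem, a compact path of non-singular solutions of $R=1$ with small $\delta$ is approximated, for large $m$, by a path of spherical surfaces.

A linear form $\phi$ on the Lie algebra of $G_\kappa$ defines a function on the model space, whose value at $p$ is $\phi$ of the unit infinitesimal rotation about $p$. In this way we obtain all linear functions on the sphere, and all affine functions on the plane. We call $\phi$ {\it invariant} if it is preserved by the holonomy $\rho$ of $P$.

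\begin{lemma}[Differential of $R$]\label{lem:dR}
The piece $P$ is singular if and only if some non-zero invariant $\phi$ vanishes at all vertices. A vector $(\delta_v)$ comes from an element of $\ker dR$ if and only if $\sum_v\delta_v\phi(v)=0$ for all invariant $\phi$. If some exponent of $P$ is non-integral, then $P$ is non-singular.
\end{lemma}

\begin{proof}
With $\delta$ fixed, the image of $dR$ is spanned by the images of the operators $\mathrm{Ad}_{\rho(\gamma)}-1$. This is the usual differentiation of the surface relator, carried out for $\mathrm{SU}_2$ in \cite[Sections 3.3 and 4.2]{MP3}. So this image is the common kernel of the invariant forms. Modulo this image, $\partial R/\partial\delta_v$ is $2\pi$ times the unit rotation about $v$. This gives the first two claims.

Suppose that $\rho$ contains the non-trivial rotation given by a special point. On the plane, an invariant $\phi$ is then constant. On the sphere, it attains an extremum at that vertex. In both cases $\phi=0$ if it vanishes at all vertices.
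\end{proof}

\subsection{Varying the angles}

The following result allows us to perturb the angles freely in all later constructions.

\begin{proposition}[Fibration over a chamber]\label{prop:fibration}
Let $U$ be a convex open subset of a chamber. Then the angle map $\TS_{g,n}(U)\to U$ is a trivial $\MCG_{g,n}$-equivariant fibration.
\end{proposition}

\begin{proof}
The map is a submersion by (K2). Its product with the forgetful map to Teichm\"uller space is proper. Indeed, if there is no node, then the only piece is spherical, since otherwise \eqref{eq:GB} would be a resonance.

Let $\|\xi\|$ be the Teichm\"uller norm of the image of a tangent vector $\xi$. It is enough to show that the coordinate vectors of $U$ have lifts of bounded norm, locally uniformly over $U$. An equivariant partition of unity then gives lifted vector fields, and their flows are complete by properness.

Suppose that there is no such bound. Then there are surfaces $S_m$ with angles converging to $\bth\in U$, and unit covectors $\lambda_m\to\lambda=(\lambda_{x_1},\dots,\lambda_{x_n})$, such that $|\lambda_m(d\bth(\xi))|\leq\|\xi\|/m$ for all $\xi$. So $\lambda$ vanishes on the limit variation of the angles along any sequence of bounded deformations. We use three kinds of them.

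Let $P$ be a piece with some non-integral exponent. It is non-singular, so every element of $\ker dR$ is a limit of bounded deformations. By Lemma~\ref{lem:dR}, there is an invariant $\phi_P$ with $\phi_P(v)=\lambda_{x(v)}$ at all vertices. If $P$ is flat, then $\phi_P$ is the constant $\lambda_{x(P)}$.

If a non-integral band joins $Q$ and $Q'$, we insert wedges on both sides and widen the band. This gives $\phi_Q=-\phi_{Q'}$. If $x_i$ is a tip of $Q$, we insert a wedge and widen the cap. This gives $\phi_Q=-\lambda_{x_i}$.

Choose $i$ with $\lambda_{x_i}\neq0$, and consider the pieces that can be reached from the piece containing $x_i$ through non-integral necks. For a special point $p$ with non-integral exponent $e_p$ on such a piece $P$, set $\varepsilon_p=\phi_P(p)/|\lambda_{x_i}|$. On a spherical piece these points are extrema of $\phi_P$. So the relations above give $\varepsilon_p=\pm1$ for all $p$.

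On each piece we have $\sum_p\varepsilon_pe_p\in\ZZ$. For a flat piece this is \eqref{eq:GB}. For a spherical piece it holds because the holonomy consists of rotations about the axis of $\phi_P$. The two points of a neck give opposite terms. Summing over all these pieces, we obtain a resonance that involves $\th_i$.
\end{proof}

\subsection{Integral necks}

We say that the sequence $(S_m)$ {\it can be modified} to $(S'_m)$ if, for large $m$, the two surfaces are joined by a path along which the angles change by less than any amount fixed in advance. The aim of this subsection is to remove integral necks in this way.

\begin{lemma}[Integral bands]\label{lem:bands}
Suppose that a band of angle $j\in\ZZ_{\geq0}$ joins ends of flat pieces $Q_1,Q_2$ of scales $s_1,s_2$.
\begin{itemize}
\item[(i)] The sequence can be modified so that the band becomes non-integral, while the pieces change arbitrarily little.
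\item[(ii)] Suppose that $Q_1\neq Q_2$, that the holonomies of the two ends are translations of lengths $t_1,t_2>0$, and that $s_2t_2=2s_1t_1$. Then the sequence can be modified so that the node disappears and $Q_1,Q_2$ merge into one flat piece.
\end{itemize}
\end{lemma}

\begin{proof}
Cut along large circles in the two ends. Develop the annulus between them, together with the paths coming from $x(Q_1)$ and $x(Q_2)$, and let $A_1,A_2$ be the images of these two points in the unit sphere. The holonomy of the annulus is a unit quaternion close to $1$. Call $X$ its imaginary part. After a small perturbation of $S_m$ we have $X\neq0$. Put
\[
\mu_1=\langle X,A_1\rangle,\qquad \mu_2=-\langle X,A_2\rangle,\qquad \tau_i=|X\times A_i| .
\]
Then $\mu_i\to0$ and $\tau_i=O(s_i)$. A wedge at $x(Q_i)$ preserves $\tau_i$ and can give $\mu_i$ any small value. The two boundary holonomies remain conjugate as long as
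\[
\mu_1^2+\tau_1^2=\mu_2^2+\tau_2^2=|X|^2 .
\]
Number the two sides so that $\tau_1\leq\tau_2$, and choose $\sigma=\pm1$ with $\sigma\mu_1\geq|\mu_2|$. The angle $\psi_i$ between $\sigma X$ and $A_i$ is given by $\cos\psi_1=\sigma\mu_1/|X|$ and $\cos\psi_2=-\sigma\mu_2/|X|$. The difference between the longitudes of $A_1$ and $A_2$ is a free parameter.

Given such data with $X$ small, we can fill in the annulus as follows, for a suitable constant $L$.
\begin{itemize}
\item Let $j\geq1$ and $d(A_1,A_2)\geq L\max s_i$. The holonomy moves a point at distance $r$ from $A_i$ by $O(|X|r+\tau_i)$, which is small compared with $r$ beyond the cutting circles. So the $j$-fold cyclic cover branched at $A_1,A_2$ can be cut and reglued, as for a wedge, to fit the two boundary circles.
\item Let $j=0$, $\sigma=1$ and $\psi_2-\psi_1\geq L\max s_i$. Take the two circles to be parallels, and use the region between them in the thin football with this holonomy.
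\end{itemize}
The annulus depends continuously on the data. By Proposition~\ref{prop:limits}(iii), our band is of this form. We first make the two longitudes opposite. This does not decrease $d(A_1,A_2)$, which becomes $\psi_1+\psi_2$. Now fix a small $\eta>0$ and vary $\sigma\mu_2$, keeping $\sigma\mu_1=(\mu_2^2+\tau_2^2-\tau_1^2)^{1/2}$.

(i) Increase $\sigma\mu_2$ to $\eta$. While $\sigma\mu_2\leq0$, the quantities $\psi_1+\psi_2$ and $\psi_2-\psi_1$ do not decrease. Afterwards $\psi_2\geq\pi/2$ does not decrease and $\psi_1$ does not increase. So the annulus exists throughout. At the end $\psi_1\to0$ and $\psi_2\to\pi$, and we have a band whose angle is close to $j$ but different from it.

(ii) Here $\tau_2/\tau_1\to2$ and $\tau_i\asymp s_1\asymp s_2$. Decrease $\sigma\mu_2$ to $-\eta$. Throughout we have $\psi_2-\psi_1\geq(\tau_2-\tau_1)/|X|\geq cs_2/\eta$, so the annulus exists if $\eta$ is small. At the end $\psi_i=O(s_2/\eta)$. Hence the annulus has bounded modulus, and it converges at the same scale as $Q_1$ and $Q_2$.
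\end{proof}

\begin{lemma}[Pieces without ends]\label{lem:closed}
Let $P$ be a piece without ends. The sequence can be modified so that $P$ becomes spherical and non-coaxial, while the nodes persist and the other pieces change arbitrarily little.
\end{lemma}

\begin{proof}
{\it Step 1: a singular $P$ can be made non-singular, and in the spherical case this can be done with some $\delta_v\neq0$.}

Let $\phi\neq0$ be invariant and zero at all vertices. Then the vertices develop to the geodesic $\{\phi=0\}$, and their angles are integers. The form $\phi$ is unique up to scale. Otherwise the holonomy would be trivial and all vertices would develop to one point or to two antipodal points, so that $P$ would be a sphere with at most two special points. Thus $dR$ has corank one. Let $H=\phi\circ d^2R$ be its Hessian on $\ker dR$. We claim that there are $\xi,\zeta\in\ker dR$ with
\[
H(\zeta,\zeta)=0,\qquad H(\zeta,\xi)\neq0,\qquad\delta(\zeta)=0 .
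\]

Let $P$ be spherical. By Lemma~\ref{lem:dR} there is $\xi\in\ker dR$ with some $\delta_v\neq0$. Indeed, either the invariant forms are the multiples of $\phi$, or the holonomy is trivial and there are at least three vertices on a great circle. Let $\zeta$ be a motion of $F_v$ that takes $v$ off this circle. As $b_v(0)=1$, this motion stays among the solutions, and so $H(\zeta,\zeta)=0$. Moreover $H(\zeta,\xi)$ is $2\pi\delta_v$ times the derivative of $\phi(v)$, which is non-zero.

Let $P$ be flat. We can assume that the translation vectors $t(M_i),t(N_i)$ and the developed vertices $w_v$ are real. Give $M_i,N_i$ small rotation angles $\epsilon(M_i),\epsilon(N_i)$. For all complex $t$ and $w$, to first order in $(\epsilon,\delta)$, the rotation part of $R$ is $2\pi\sum\delta_v$ and its translation part is
\[
\sqrt{-1}\,\Big(\sum_i\big(\epsilon(M_i)t(N_i)-\epsilon(N_i)t(M_i)\big)-2\pi\sum_v\delta_vw_v\Big).
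\]
At $P$ these are two real linear conditions on at least three variables $(\epsilon,\delta)$, so they have a non-zero solution $\xi$. The form $\phi$ is the real part of the translation. So we can take for $\zeta$ a suitable variation of the imaginary parts of $t$ and $w$. This proves the claim.

Solve the two submersive components of $R=1$. On the resulting manifold choose coordinates $(a,b,c)$ centred at $P$, with $\partial_a=\zeta$ and $\partial_b=\xi$. The remaining equation is $f=0$, where $f(\cdot,\cdot,0)$ has a non-degenerate saddle at the origin. One of the two branches of its zero set is transverse to $\zeta$. Away from the origin, this branch consists of non-singular solutions, and in the spherical case $\delta_v\neq0$ along it.

For large $m$ and small $c$, the corresponding function $f_m(\cdot,\cdot,c)$ is a small perturbation of this saddle. By the Morse lemma its zero set is a hyperbola or a cross. So every zero is joined, within the zero set, to a point close to that branch and at a definite distance from the origin. This completes Step 1. Note that the argument applies to all solutions in a fixed neighbourhood of $P$.

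{\it Step 2: a non-singular flat $P$ can be made spherical.} Treat $\kappa$ as a parameter in the equation, and use the implicit function theorem to increase it from $\kappa_m$ to a small constant. The circles around the vertices shrink at the new scale. We prolong their collars outwards as cones, which is possible by the estimate used for wedges. The new piece is spherical and non-singular.

{\it Step 3: a non-singular spherical $P$ can be made non-coaxial.} Let $P$ be coaxial, with $N$ vertices. Every element of $\ker dR$ is now tangent to a curve of solutions.

Suppose that the holonomy is non-trivial and $N\geq2$, and let $\phi$ span the invariant forms. By (K2) some vertex is off the axis, and every vertex with $\phi=0$ is off the axis. So the relation $\sum\delta_v\phi(v)=0$ has a solution with $\delta_v\neq0$ at some vertex off the axis. Such a vertex has integral angle. After a small deformation the holonomy contains a non-trivial rotation about it, and so it is non-coaxial.

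If the holonomy is trivial and $N\geq4$, then some $\delta\neq0$ occurs. This makes the holonomy non-trivial, and we conclude as above.

Two cases remain: trivial holonomy with $N=3$, and non-trivial holonomy with $N=1$. Compose the developing map with a path of M\"obius transformations that commute with the holonomy, so as to bring the three vertices onto a great circle, or the single vertex onto the equator. Follow this path until it comes close to its first singular solution, and apply Step 1. Now some angle is non-integral. If $N=1$, then the piece is non-coaxial by (K2). If $N=3$, then the first case applies.
\end{proof}

\begin{proposition}[Making necks non-integral]\label{prop:unlock}
The following hold.
\begin{itemize}
\item[(i)] Suppose that all bands are non-integral and that all pieces without ends are spherical and non-coaxial. Then the sequence can be modified so as to change the angle of a given conical neck by a small amount of either sign, while all pieces change arbitrarily little.
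\item[(ii)] If there is a bottom piece $K$ with at least one end, then the sequence can be modified so that $K$ changes arbitrarily little and all its exponents become non-integral.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Take a path that climbs from a marked point through the given neck. Every flat piece has an end, so we can continue until we reach a spherical piece, a tip or a band. Insert a wedge along this path.

A non-coaxial spherical piece has no non-zero invariant form, so its equation can be solved for every small $\delta$. At a tip we change the angle of the cap. At a band we insert a matching wedge, of the same sign, on the other side, and we change the angle of the band.

(ii) Apply Lemma~\ref{lem:bands}(i) to all integral bands, and Lemma~\ref{lem:closed} to all pieces without ends. Then apply (i) to the integral ends of $K$.
\end{proof}

\section{Reductions}\label{sec:red}

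From now on $U$ is a convex open subset of a chamber, and $\Ccal$ is a connected component of $\MS_{g,n}(U)$. In this section we describe regions near the boundary of $\Ccal$ in terms of simpler surfaces.

\subsection{Gluing}

Let $K$ be a connected flat surface with non-integral exponents, and remove small discs around its special points. The fundamental group has a free basis that includes loops around all special points except one vertex. Deform the holonomies of this basis slightly into $G_\kappa$, with $\kappa=s^2$ small, keeping the rotation angles at the ends fixed. Apply (K1), and close up the surface with small cones at the vertices and with large caps of footballs at the ends.

We call the resulting closed spherical surface a {\it thickening} of $K$ of scale $s$. Each end has become a conical point with an embedded ball of radius $\pi-O(s)$. The parameters of this construction form a connected set. The same construction with $\kappa=0$ shows that the exponents of $K$ can be perturbed arbitrarily, subject to \eqref{eq:GB}.

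\begin{definition}[Reduction]
A {\it reduction} $(\Sigma,K)$ consists of a spherical surface $\Sigma$ and a flat surface $K$, both possibly disconnected and with non-integral exponents, together with a matching of the ends of $K$ with distinct conical points of $\Sigma$ of the same angles. The matched points of $\Sigma$ are its {\it necks}. The vertices of $K$ and the other conical points of $\Sigma$ are the marked points. We require that the connected sum has type $(g,n)$ and that the angles at the marked points lie in $U$.
\end{definition}

Remove a small disc of radius $r$ around each neck of $\Sigma$. Remove the disc of radius $\pi-r$ around the corresponding point of a thickening of $K$ of scale $s\ll r$. Gluing the boundaries gives a spherical surface $\Sigma\#K$. All surfaces obtained in this way lie in one component of $\MS_{g,n}(U)$, to which we say that $(\Sigma,K)$ {\it belongs}. If this component is $\Ccal$, we also say that $\Ccal$ {\it contains} $K$. Tips are represented by components of $\Sigma$ that are footballs with one neck and one marked point.

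\begin{lemma}[Properties of reductions]\label{lem:red}
The following hold.
\begin{itemize}
\item[(a)] Reductions that are joined by a path belong to the same component.
\item[(b)] Suppose that a sequence in $\Ccal$, with limit angles in $U$, has a bottom piece with non-integral exponents. Then $\Ccal$ contains a small perturbation of this piece.
\item[(c)] Suppose that $\Sigma=\Sigma'\#K'$. Let $K'\cup K$ be the flat surface obtained by gluing a small copy of $K$ into those vertices of $K'$ that are necks of $\Sigma$. Then $(\Sigma,K)$ and $(\Sigma',K'\cup K)$ belong to the same component, up to small perturbations of the exponents.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The scales can be chosen uniformly small along a compact path.

(b) By Proposition~\ref{prop:limits} we can cut $S_m$ along parallels in the ends of the piece, and cap both sides. One side is a thickening of a nearby flat surface, and the other side is $\Sigma$. Decreasing the scale of the thickening only improves the condition $s\ll r$.

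(c) Take the two scales small, and with a small fixed ratio if $K$ and $K'$ are attached to each other. Then $(\Sigma'\#K')\#K$ is also a gluing of $\Sigma'$ with a thickening of $K'\cup K$.
\end{proof}

By (K2), the angles of a component of $\Sigma$ that is not a football can be perturbed freely. So the exponents of a reduction can be perturbed subject only to \eqref{eq:GB} and to the equality of the two angles of each football. We will always take them {\it generic}, that is, satisfying no further affine relation with rational coefficients. In particular, the components of $\Sigma$ other than footballs have non-resonant angles.

We say that such a component $\Sigma_0$ {\it contains} $K'$ if it can be deformed, with an arbitrarily small change of its angles, to a gluing $\Sigma_0'\#K'$. By (a) and (c), $\Ccal$ then contains $K'\cup K$.

\begin{lemma}[Regrouping]\label{lem:regroup}
Suppose that $\Ccal$ contains a flat sphere with four special points, whose exponents satisfy $e_1+e_2>1$. Then $\Ccal$ contains the pants $(e_1,e_2,1-e_1-e_2)$, which has no bubbles and encloses the first two points.
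\end{lemma}

\begin{proof}
There are at most three ends, so at most one football imposes an equality between two exponents. Hence no sum $e_i+e_j$ is constant on the set of admissible exponents, and generically none is an integer. By Lemma~\ref{lem:spheres}(ii), our sphere can be deformed to the union of the pants $(e_1+e_2-1,e_3,e_4)$ and a small copy of $(e_1,e_2,1-e_1-e_2)$. We conclude by Lemma~\ref{lem:red}(a,c).
\end{proof}

\begin{lemma}[Triangles near a facet]\label{lem:facet}
Suppose that the angles of a triangle approach a generic point of a facet of its tetrahedron. Then the triangle becomes a thickening of the pants $(\pm\th_1,\pm\th_2,\pm\th_3)$, where the signs are those of the facet, normalized so that the sum is positive.
\end{lemma}

\begin{proof}
By (K3) the limit piece is not spherical. So it is a pants, and \eqref{eq:GB} determines the signs.
\end{proof}

\subsection{Existence of small pants}

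\begin{proposition}[Every component contains a pants]\label{prop:pants}
If $(g,n)\neq(0,3)$, then $\Ccal$ contains a pants.
\end{proposition}

\begin{proof}
We first show that no component of $\MS_{g,n}(\bth)$ is compact, for $\bth\in U$. The marked $\CP^1$-structures with regular singularities of exponents $\bth$ form an affine bundle $\mathcal P$ over Teichm\"uller space. Their holonomies are irreducible, because $\bth$ is non-resonant. So the real part of Goldman's complex symplectic form pulls back to a closed invariant $2$-form on $\mathcal P$.

By (K2) and \cite[Proposition VI]{MP3}, its restriction to $\TS_{g,n}(\bth)$ is symplectic. Its top power would have non-zero integral over a compact component of $\MS_{g,n}(\bth)$. This is impossible, since
\[
H^{6g-6+2n}(\mathcal P/\MCG_{g,n};\RR)=H^{6g-6+2n}(\Mcal_{g,n};\RR)=0 .
\]

So $\Ccal$ contains a divergent sequence with constant angles. Its limit has a node, by the properness noted in the proof of Proposition~\ref{prop:fibration}. Hence it has a bottom piece with an end. By Proposition~\ref{prop:unlock}(ii) and Lemma~\ref{lem:red}(b), $\Ccal$ contains a connected flat surface $K$ with an end. Choose one for which $3g'-3+N$ is minimal.

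If $K$ is not a pants, then degenerate it by Lemma~\ref{lem:flat-deg} and glue it to $\Sigma$ at scales that tend to zero fast enough. The limit of this sequence has new nodes inside $K$, and all pieces inside $K$ are flat. Descending through vertices, we find a bottom piece strictly smaller than $K$. Proposition~\ref{prop:unlock}(ii) and Lemma~\ref{lem:red}(b) now contradict minimality.
\end{proof}

A pants contained in $\Ccal$ has at least one vertex and at least one end. We call it a {\it fusion} if it has two vertices, and a {\it splitting} if it has one. A splitting is {\it separating} if $\Sigma$ is disconnected. By \eqref{eq:GB}, the vertex of a splitting has angle greater than $1$.

In particular, Lemma~\ref{lem:regroup} has the following consequence.
\begin{itemize}
\item[$(*)$] If $\Ccal$ contains a four-pointed flat sphere with two vertices, one of which has angle greater than $1$, then $\Ccal$ contains a fusion.
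\end{itemize}

\section{Connectedness}\label{sec:conn}

Let now $g\geq1$, and assume $\chi>0$ on $U$. We will show by induction on $3g-3+n$ that $\MS_{g,n}(U)$ is connected. The case $(g,n)=(1,1)$ follows from (K4) and Proposition~\ref{prop:fibration}, so we exclude it.

\subsection{The standard component}

\begin{definition}[Standard reduction]
Let $a=\chi(\bth)/2$, which is not an integer. A reduction is {\it standard} if $\Sigma$ is a football of angle $a$, and $K$ is a connected flat surface of genus $g-1$ without bubbles, with vertices $\th_1,\dots,\th_n$ and two ends $-a$.
\end{definition}

By (K5), standard reductions exist and form a connected set. So they all belong to one component, which we call {\it standard}. We must show that $\Ccal$ is standard.

Let $(\Sigma,P)$ belong to $\Ccal$, with $P$ a pants. Let $\Sigma_1$ be a component of $\Sigma$ of genus $g_1\geq1$ and of area $4\pi a_1$. By induction it contains the flat part of its own standard reduction, and by (K5) the conformal type of this flat part is arbitrary. Hence $\Sigma_1$ contains the following pants without bubbles:
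\begin{itemize}
\item[(P1)] $(\alpha,\alpha',1-\alpha-\alpha')$, for any two of its conical points with $\alpha+\alpha'>1$;
\item[(P2)] $(\alpha,-a_1,1+a_1-\alpha)$, for any of its conical points with $\alpha>1+a_1$. Here the end $-a_1$ lies along a non-separating curve.
\end{itemize}
By Gauss--Bonnet, some angle of $\Sigma_1$ exceeds $1$. If $\Sigma_1$ has one conical point, then its angle is $2a_1+2g_1-1>1+a_1$. If it has two, then the larger angle exceeds $a_1+g_1\geq1+a_1$.

\begin{lemma}[Moves through a component of positive genus]\label{lem:moves}
Let $(\Sigma,P)$ and $\Sigma_1$ be as above.
\begin{itemize}
\item[(i)] If $P$ is a fusion, then $\Ccal$ is standard.
\item[(ii)] If $P$ is a splitting and $\Sigma_1$ has a marked point, then $\Ccal$ contains a fusion.
\item[(iii)] If $P$ is a separating splitting and $\Sigma_1$ has no marked point, then $\Ccal$ contains a non-separating splitting.
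\item[(iv)] If $P$ is a non-separating splitting and $n=1$, then $\Ccal$ is standard.
\end{itemize}
\end{lemma}

\begin{proof}
In each case we find a pants $P'$ in $\Sigma_1$ that has exactly one neck $\alpha$ among its vertices, and we apply Lemma~\ref{lem:regroup} to the four-pointed sphere $P'\cup P$.

(i) If $n\geq3$, take $P'$ of type (P1), with vertices $\alpha$ and a marked point. If $n=2$, take it of type (P2). The two vertices of $P$ have sum greater than $1$, and regrouping them gives a fusion without bubbles. Its complement has genus $g$ and $n-1$ conical points, so by induction it can be taken to be a standard gluing. By Lemma~\ref{lem:red}(c) we obtain a standard reduction.

(ii) Some neck $\alpha$ and some marked point $x_j$ of $\Sigma_1$ satisfy $\alpha+\th_j>1$. Take the corresponding $P'$ of type (P1), and apply $(*)$.

(iii) Take $P'$ of type (P2). The sphere $P'\cup P$ has one vertex and three ends. By \eqref{eq:GB} the vertex can be regrouped with any of the ends, and we choose the end $-a_1$.

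(iv) Here $\Sigma_1=\Sigma$ has two conical points. Take $P'$ of type (P2) at the larger one, and regroup the vertex of $P$ with the other end of $P$. This gives a non-separating splitting without bubbles. Its complement has genus $g-1=g_1\geq1$, and we conclude as in (i).
\end{proof}

If $g\geq2$, then the complement of any pants has a component of positive genus. So Proposition~\ref{prop:pants} and Lemma~\ref{lem:moves} already show that $\Ccal$ is standard. It remains to treat genus one.

\subsection{Genus one}

\begin{proposition}[Fusions in genus one]\label{prop:genus1}
If $g=1$ and $n\geq2$, then $\Ccal$ contains a fusion.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:pants} we can assume that $\Ccal$ contains a splitting. Call a separating splitting {\it good} if the component of genus one has a marked point. By Lemma~\ref{lem:moves}(ii), it is enough to find a fusion or a good splitting. Note that a component of genus zero with only one neck always has a marked point, by (K2).

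{\it The case $n=2$.} By Lemma~\ref{lem:moves}(ii,iii) we can assume that the splitting is non-separating, say $P=(\th_1,-\alpha,-\beta)$. Then $\Sigma$ is the triangle with angles $\alpha,\beta,\th_2$. Vary $\alpha$ and $\beta$ with fixed sum. The resulting segment in the tetrahedron has one endpoint on the facet with signs $\pm(\alpha-\beta-\th_2)$, and one on the facet with signs $\pm(\alpha-\beta+\th_2)$.

If $x_2$ were an end of both limit pants, then we would have $\alpha-\beta\geq\th_2+1$ at the first endpoint and $\alpha-\beta\leq-\th_2-1$ at the second. This is impossible inside a unit cube. So at one endpoint the vertices of the limit pants are $x_2$ and exactly one neck. We conclude by $(*)$.

From now on $n\geq3$.

{\it Separating splittings.} Let $P=(\th_1,-\alpha,-\beta)$ be separating but not good. Say that $\beta$ lies on a torus with no other conical point, and that $\alpha$ lies on a sphere $\Sigma_0$ with $n-1\geq2$ marked points.

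If $\Sigma_0$ is not a triangle, then it contains a pants $P'$ by Proposition~\ref{prop:pants}. If it is a triangle, then $\alpha$ can vary in an interval of length less than $1$, with $\alpha+\beta$ fixed. In at least one direction $\beta$ meets no integer. In that direction the torus can follow, by Proposition~\ref{prop:fibration}, until $\Sigma_0$ becomes a thickening of a pants $P'$.

If $\alpha$ is not a vertex of $P'$, then $\Ccal$ contains $P'$. It is either a fusion or a separating splitting with $x_1$ on the side of genus one.

If $\alpha$ is a vertex of $P'$, then $P'\cup P$ has exponents $(\th_1,-\beta,e_3,e_4)$. If $e_3$ or $e_4$ is positive, then we apply $(*)$. Otherwise we regroup $\th_1$ with $e_3$. The resulting splitting is good, because there is a marked point beyond the end $e_4$.

{\it Non-separating splittings.} It is now enough to find a fusion or any separating splitting. Choose a reduction $(\Sigma,P_1\sqcup\dots\sqcup P_r)$ in $\Ccal$, where the $P_i$ are non-separating splittings and $r\geq1$ is maximal. Then $\Sigma$ consists of $r$ spheres with two necks each, which alternate with the $P_i$ along a cycle. We number the marked points so that $x_i$ is the vertex of $P_i$.

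Suppose first that some component $\Sigma_0$ contains a pants $P'$, or is a thickening of it. There are four possibilities.

(A) {\it No neck is a vertex of $P'$.} Then $\Ccal$ contains $P'$. By maximality of $r$, it is a fusion or a separating splitting.

(B) {\it Exactly one neck is a vertex of $P'$}, say a neck attached to $P_i$. Then $P'\cup P_i$ is a four-pointed sphere. Two of its special points are ends that lie on the cycle, and the other two are $x_i$ and a point off the cycle. By \eqref{eq:GB} we can regroup the latter two. This gives a fusion or a separating splitting.

(C) {\it Both necks are vertices of $P'$, and $r\geq2$.} Say that they are attached to $P_i$ and $P_l$, and let $\alpha$ be the one attached to $P_l$. Consider the surface obtained by gluing in all the pants except $P_l$, for which $\alpha$ is a marked point. It contains the four-pointed sphere $P'\cup P_i$. Regrouping $x_i$ with $\alpha$, we get a pants $P''$ with these two vertices. Then $(*)$ applies to $P''\cup P_l$.

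(D) {\it Both necks $\alpha,\beta$ are vertices of $P'$, and $r=1$.} Since $n\geq3$, the third point of $P'$ is an end, attached to a surface $\Sigma'$ that is not a football. Decrease $\beta$ with $\alpha+\beta$ fixed, until one of the two angles tends to an integer. The other one does not, because $\alpha+\beta\equiv\th_1$ modulo $\ZZ$.

Glue at scales that tend to zero fast enough. The limit pieces are $\Sigma'$ and two pants, and they are joined by exactly one integral neck. If this neck is a band, then Lemma~\ref{lem:bands}(i) and Lemma~\ref{lem:red}(b) bring us to case (B). If it is conical, then Proposition~\ref{prop:unlock}(i) lets us pass this integer and continue to decrease $\beta$. There are finitely many integers to pass, and a neck of angle $0$ is a band. So we eventually reach case (B).

By Proposition~\ref{prop:pants}, we are left with the case in which every component of $\Sigma$ is a football or a triangle. Then $n\leq2r$, and so $r\geq2$. If there is no triangle, then $r=n\geq3$. In that case we glue $P_1$ to its two adjacent footballs. This leaves $r-1\geq2$ pants and creates one triangle, close to the facet that corresponds to $P_1$.

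In either case, take a chain of pants and footballs that runs from a triangle to the next triangle along the cycle (possibly the same one). Vary the angles of its necks, keeping $\bth$ and all other necks fixed. By \eqref{eq:GB} this is a one-parameter family. If we have created a triangle, then we choose the direction so that it does not exit through the facet of $P_1$.

Stop as soon as a triangle reaches the boundary of its tetrahedron or the angle of a football reaches an integer. By genericity only one such event occurs, and a triangle can only reach a generic point of a facet.

In the first case the triangle becomes a thickening of a pants $P'$. If no neck were a vertex of $P'$, then $P'$ would be a non-separating splitting. This is excluded by the maximality of $r$, or by our choice of direction if the triangle was created. So (B) or (C) applies.

In the second case the football joins two distinct pants $P_i,P_l$. By Lemma~\ref{lem:spheres}(i), they converge to pants with non-zero translations at the two ends. Their scales are at our disposal, so we can apply Lemma~\ref{lem:bands}(ii). It produces a four-pointed bottom piece with vertices $x_i,x_l$ and two non-integral ends. We conclude by Lemma~\ref{lem:red}(b) and $(*)$.
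\end{proof}

\subsection{Proof of the main theorems}

\begin{proof}[Proof of Theorem \ref{main:moduli}]
By Proposition~\ref{prop:pants}, Lemma~\ref{lem:moves} and Proposition~\ref{prop:genus1}, every component of $\MS_{g,n}(U)$ is standard. This completes the induction. By Proposition~\ref{prop:fibration}, the fibre $\MS_{g,n}(\bth)$ is connected for every $\bth\in U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main:teich}]
Consider first $(g,n)=(1,1)$. By \cite[Theorem B]{EMP}, every torus is cut by three geodesic loops into two congruent balanced triangles, in the terminology of that paper. It is also shown there that the balanced triangles of given area form a connected surface, whose boundary consists of semi-balanced ones. Moreover, a torus glued from semi-balanced triangles has two such triples of loops, which differ by a flip of one loop.

Hence the marked tori that are cut in this way along loops of three given slopes form a connected set. These sets cover $\TS_{1,1}(\th)$, and they meet whenever the triples of slopes differ by a flip. Since any two triples are related by flips, $\TS_{1,1}(\th)$ is connected.

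In general, fix a non-separating curve $\gamma$. Consider the component of $\TS_{g,n}(U)$ that contains the standard gluings whose football lies along $\gamma$. By Theorem~\ref{main:moduli} and Proposition~\ref{prop:fibration}, it is enough to show that its stabilizer $\Gamma$ is the whole $\MCG_{g,n}$.

By (K5) the marked flat surfaces in these gluings form a connected set, and the gluings can be twisted freely along $\gamma$. So $\Gamma$ contains the Dehn twists along $\gamma$ and along all curves disjoint from $\gamma$.

Let now $\gamma'$ meet $\gamma$ once. Degenerate the flat surface along the boundary of a neighbourhood of $\gamma\cup\gamma'$, so that it splits off the pants $(2a+1,-a,-a)$. By Lemma~\ref{lem:red}(c), our component contains a reduction whose spherical part is a torus with one conical point of angle close to $2a+1$, containing $\gamma\cup\gamma'$. By the first case, $\Gamma$ contains the Dehn twist along $\gamma'$, up to a twist along the boundary of the neighbourhood, which already lies in $\Gamma$.

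Finally, $\MCG_{g,n}$ is generated by the Dehn twists along a collection of non-separating curves that meet pairwise at most once \cite[Section 4.4]{FM}, and we can take $\gamma$ to be one of them. Hence $\Gamma=\MCG_{g,n}$.
\end{proof}

\end{document}
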